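\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\renewcommand{\theenumi}{\roman{enumi}}

\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\e}{\varepsilon}

\title[Quasi-isometric rigidity over function fields]{Quasi-isometric rigidity for $S$-arithmetic groups over function fields}
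\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65 (primary), 20G30, 20E42, 22E40 (secondary)}

\begin{document}

\begin{abstract}
We prove quasi-isometric rigidity for all finitely generated non-cocompact $S$-arithmetic subgroups of simple groups over global function fields, for instance for $\SL_2(\IF_q[t,t^{-1}])$. Two finitely generated non-uniform irreducible lattices in positive characteristic are therefore quasi-isometric only if they are commensurable.
\end{abstract}

\maketitle

\section{Introduction}

A non-uniform irreducible lattice in a semisimple group is expected to be determined by its coarse geometry, up to finite index and finite kernels. In this paper we prove this in positive characteristic (Theorem~\ref{thm:main} and Corollary~\ref{cor:lattices}). Let $\Gamma$ be a finitely generated $S$-arithmetic subgroup of an isotropic simple group over a global function field. We show that every quasi-isometry of $\Gamma$ is at finite distance from an isomorphism between subgroups of finite index, and that every finitely generated group quasi-isometric to $\Gamma$ is virtually isomorphic to it. There is no restriction on the characteristic, on the type of the group or on the ranks of the local factors.

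In characteristic zero the problem was solved by Schwartz \cite{Sch95,Sch96}, Farb--Schwartz \cite{FS}, Eskin \cite{Esk}, Taback \cite{Tab}, Taback--Whyte \cite{TW} and Wortman \cite{Wor07,Wor11}. Over function fields the closest result is in \cite{Wor07}: if no local factor has rank one, then every quasi-isometry comes from an automorphism of the ambient group that maps $\Gamma$ to within finite Hausdorff distance of itself. Whether such an automorphism commensurates $\Gamma$ is left open there, since the argument in characteristic zero rests on Ratner's theorem. (As far as we recall, Wortman has also considered the example $\PGL_n(\IF_q[t])$, and we claim no priority for it.) We know of no earlier rigidity theorem for these groups in the presence of a factor of rank one. The method of Schwartz and Taback does not carry over, because pattern preserving quasi-isometries of lamplighter groups need not be affine \cite{DMM}.

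R\"uping \cite{Rue} used the canonical filtration of Grayson \cite{Gra} to cover the thin part of a product of buildings by open sets with parabolic stabilizers, and he deduced the Farrell--Jones conjecture for $S$-arithmetic groups. His sets are cut out by Lipschitz functions, sets of the same type are disjoint, and the complement stays cocompact however much the sets are shrunk. We use similar properties of Harder's reduction theory \cite{Har} for a different purpose. They allow us to recover the rational parabolic subgroups, together with their heights, from the metric alone. This reduces rigidity to a finiteness statement about permutations of the parabolic subgroups.

We also have to extend quasi-isometries of $\Gamma$ to the product of buildings. For $|S|\geq 2$ we prove this here, allowing factors of rank one. For $|S|=1$ we quote it from \cite{Wor07}.

\tableofcontents

\section{Axiomatic setting}\label{sec:axioms}

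A map $\varphi$ of metric spaces is an \emph{$(L,C)$-quasi-isometric embedding} if
\[L^{-1}d(x,y)-C\le d(\varphi x,\varphi y)\le Ld(x,y)+C\]
for all $x,y$. It is an \emph{$(L,C)$-quasi-isometry} if its image is also $C$-dense. Let $\Gamma$ be a finitely generated group with a word metric. We write $\QI(\Gamma)$ for the group of its quasi-isometries modulo finite distance. We write $\Comm(\Gamma)$ for the group of isomorphisms between subgroups of finite index, modulo agreement on a subgroup of finite index.

\begin{definition}
The group $\Gamma$ is \emph{rigid} if the following two statements hold.
\begin{enumerate}
\item The natural map $\Comm(\Gamma)\to\QI(\Gamma)$ is an isomorphism.
\item Every finitely generated group quasi-isometric to $\Gamma$ has a subgroup of finite index that maps with finite kernel onto a subgroup of finite index in $\Gamma$.
\end{enumerate}
\end{definition}

Rigidity depends only on the abstract commensurability class. The next proposition collects what we have to verify. Its proof is a standard quasi-action argument, as in \cite{Sch95}.

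\begin{proposition}\label{prop:axioms}
Let $\Gamma$ be a finitely generated group such that
\begin{enumerate}
\item\label{ax:icc} no element other than $1$ has a finite conjugacy class,
\item\label{ax:uniform} for all $L,C$ there is a $D$ such that two $(L,C)$-quasi-isometries of $\Gamma$ at finite distance are at distance at most $D$,
\item\label{ax:finite} for all $L,C$ the $(L,C)$-quasi-isometries lie in finitely many cosets $\Gamma[\varphi]\subset\QI(\Gamma)$.
\end{enumerate}
Then $\Gamma$ is rigid.
\end{proposition}

\begin{proof}
By (\ref{ax:icc}), left multiplication embeds $\Gamma$ in $\QI(\Gamma)$. A commensuration $\rho$ satisfies $[\rho(\gamma)]=[\rho][\gamma][\rho]^{-1}$ on its domain. So $\Comm(\Gamma)\to\QI(\Gamma)$ is injective.

Let $\varphi$ be a quasi-isometry. All maps $\gamma'\varphi\gamma$ with $\gamma,\gamma'\in\Gamma$ have the same constants. By (\ref{ax:finite}) the stabilizer $\Gamma_1$ of the coset $\Gamma[\varphi]$ under right multiplication has finite index in $\Gamma$. We get an injective homomorphism $\rho\colon\Gamma_1\to\Gamma$ with $[\varphi\gamma]=[\rho(\gamma)\varphi]$. By (\ref{ax:uniform}) the distance from $\varphi(\gamma)$ to $\rho(\gamma)\varphi(1)$ is bounded independently of $\gamma\in\Gamma_1$. Hence $\rho$ is at finite distance from $\varphi$. In particular its image is coarsely dense and has finite index.

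Now let $\psi\colon\Lambda\to\Gamma$ be a quasi-isometry with quasi-inverse $\bar\psi$. The maps $\varphi_\lambda=\psi\lambda\bar\psi$, $\lambda\in\Lambda$, are quasi-isometries with common constants, and $\rho(\lambda)=[\varphi_\lambda]$ defines a homomorphism $\Lambda\to\QI(\Gamma)$. By (\ref{ax:finite}) the subgroup $\Lambda_1=\rho^{-1}(\Gamma)$ has finite index. By (\ref{ax:uniform}) the map $\rho\colon\Lambda_1\to\Gamma$ is at finite distance from the quasi-isometry $\lambda\mapsto\varphi_\lambda(1)$. So it has finite kernel and an image of finite index.
\end{proof}

\section{Reduction theory}\label{sec:filtration}

\begin{convention}\label{conv}
Let
\begin{itemize}
\item $K$ be a global function field, $S$ a finite nonempty set of places, and $\calo_S$ the ring of $S$-integers,
\item $\bG$ be a simply connected, absolutely almost simple $K$-group of $K$-rank $r\geq1$,
\item $G_v=\bG(K_v)$ and $G=\prod_{v\in S}G_v$,
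\item $X_v$ be the Bruhat--Tits building of $G_v$, scaled so that its alcoves have diameter one, and $X=\prod_{v\in S}X_v$ with the product $\mathrm{CAT}(0)$ metric,
\item $\Gamma\subset\bG(\calo_S)$ be a principal congruence subgroup that meets the centre trivially,
\item $o\in X$ be a vertex, $X_0=\Gamma o$, and $\delta(x)=d(x,X_0)$,
\item $\Xi$ be the set of maximal proper parabolic $K$-subgroups of $\bG$, which we call \emph{cusps}.
\end{itemize}
We assume throughout that $\dim X=\sum_{v\in S}\rk_{K_v}\bG\geq2$. The \emph{rank} of a place $v$ is $\dim X_v$.
\end{convention}

\begin{remark}\label{rem:facts}
We use the following known facts.
\begin{enumerate}
\item\label{fact:lmr} $\Gamma$ is a Zariski dense lattice in $G$ \cite{Har,Mar}. It is finitely generated exactly under our assumption on $\dim X$ \cite{Beh}. The orbit map $\Gamma\to X_0$ is a quasi-isometry for the metric induced from $X$ \cite[Theorem~A]{LMR}. So we may study quasi-isometries of $X_0$ instead of $\Gamma$.
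\item\label{fact:dense} If $|S|\geq2$, then $\Gamma$ is dense in each $G_v$ \cite{Pra77}. For a compact open subgroup $U\subset G_v$, let $\Gamma\cap U$ denote the group of elements of $\Gamma$ whose $v$-component lies in $U$. It is a lattice in $\prod_{u\neq v}G_u$, so it is unbounded in each $G_u$ with $u\ne v$.
\item\label{fact:open} $G_v$ is generated by its root groups \cite[Chapter~I, \S2.3]{Mar}, and its proper open subgroups are compact \cite{Pra82}.
\end{enumerate}
\end{remark}

Our Busemann functions increase towards their centre, so they are concave and $1$-Lipschitz. Each parabolic $K$-subgroup determines an open face of every spherical building $\partial X_v$, and hence one of $\partial X$.

\begin{example}
Let $\bG=\SL_n$. A cusp is a subspace $0\neq W\subsetneq K^n$, and a point $x\in X$ assigns to it a number $\log\vol_W(x)$. Plot these numbers against the ranks. The vertices of the lower convex hull form the canonical filtration of $x$ \cite{Gra,Rue}. Up to a positive factor,
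\[h_W(x)=\tfrac{\rk W}{n}\log\vol_{K^n}(x)-\log\vol_W(x)\]
is a Busemann function. The jumps of the slope along a flag are the simple roots evaluated on the vector of these functions. They measure the quantities $c_W$ of \cite{Rue}, which cannot be positive for two incomparable subspaces at the same point.
\end{example}

For general $\bG$ the role of $\log\vol_W$ is played by the logarithmic covolume of the Lie algebra of the unipotent radical of a cusp. The corresponding theory is due to Harder \cite[\S\S2.2--2.3]{Har}; see \cite{BKW} for its translation into Busemann functions.

\begin{theorem}[Harder]\label{thm:harder}
There are Busemann functions $h_Q\colon X\to\IR$, $Q\in\Xi$, with the following properties.
\begin{enumerate}
\item\label{h:inv} We have $h_{\gamma Q}(\gamma x)=h_Q(x)$ for $\gamma\in\Gamma$, and $\Gamma\backslash\Xi$ is finite.
\item\label{h:sum} We have $h_Q(x)=\sum_vh_{Q,v}(x_v)$, where $h_{Q,v}$ is a positive multiple of a Busemann function on $X_v$ whose centre $\xi_{Q,v}$ lies in the face of $Q$.
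\item\label{h:finite} For all $x\in X$ and $t\in\IR$ only finitely many $Q$ satisfy $h_Q(x)\geq t$.
\end{enumerate}
For a minimal parabolic $K$-subgroup $P$, let $Q_1,\dots,Q_r$ be the cusps containing it, ordered by type, and put $H_P=(h_{Q_1},\dots,h_{Q_r})\colon X\to\IR^r$. The coordinates of $\IR^r$ are identified with positive multiples of the fundamental weights, so the simple roots $\alpha_i$ become linear forms on $\IR^r$. There are constants $c_0,c_1\geq 0$ such that:
\begin{enumerate}
\setcounter{enumi}{3}
\item\label{h:reduce} For every $x$ some $P$ \emph{reduces} $x$, that is, $\alpha_i(H_P(x))\geq-c_0$ for all $i$.
\item\label{h:unique} If $P$ and $P'$ reduce $x$ and $\alpha_i(H_P(x))>c_1$, then $P'\subset Q_i$.
\item\label{h:compact} For every $t$ the function $\delta$ is bounded on $\bigcup_P\{x\mid |H_P(x)|\le t\}$.
\end{enumerate}
\end{theorem}

For $0\ne a\in\IR^r_{\geq0}$ the function $h_{P,a}=\sum_ia_ih_{Q_i}$ is a positive multiple of a Busemann function. We always scale $a$ so that this multiple is one. Then $a$ ranges over a compact set that does not depend on $P$. The centre $\xi(P,a)\in\partial X$ lies in the face of $\bigcap_{a_i>0}Q_i$, and for fixed $P$ it determines $a$. We call these centres the \emph{rational points} of $\partial X$.

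\begin{lemma}\label{lem:depth}
There is a constant $C_1$ such that $h_{P,a}\le\delta+C_1$ for all $P$ and $a$, and such that for each $x$ there are $P$ and $a$ with $h_{P,a}(x)\geq\delta(x)-C_1$.
\end{lemma}

\begin{proof}
By (\ref{h:inv}) and (\ref{h:finite}) the functions $h_Q$ have a common upper bound on $X_0$. This gives the first inequality.

Let $P$ reduce $x$, and let $A$ be an apartment through $x$ whose boundary contains the face of $P$. The map $H_P$ is affine on $A$. Give $\IR^r$ the inner product that turns its linear part into an orthogonal projection. This inner product is invariant under the relative Weyl group. So for $u$ in the cone $\{\alpha_1,\dots,\alpha_r\geq0\}$ the form $\langle u,-\rangle$ is a nonnegative combination of the coordinates.

Choose $u\ne0$ in this cone at bounded distance from $H_P(x)$. There is an $x'\in A$ with $d(x,x')=|u|$ and $H_P(x')=H_P(x)-u$. By (\ref{h:compact}) we get $\delta(x)\le|u|+O(1)$. The function $h_{P,a}=\langle u/|u|,H_P(-)\rangle$ takes the value $|u|+O(1)$ at $x$.
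\end{proof}

\begin{corollary}\label{cor:rankone}
Let $r=1$ and put $B_Q(t)=\{x\mid h_Q(x)>t\}$. Then $|\delta-\max_Qh_Q|\le C_1$, and for some $t_0$ the horoballs $B_Q(t_0)$ are pairwise disjoint.
\end{corollary}

\begin{proof}
This is Lemma~\ref{lem:depth} together with Theorem~\ref{thm:harder}(\ref{h:unique}).
\end{proof}

\section{Apartments in the thick part}\label{sec:apartments}

The use of generic flats close to a lattice goes back to Eskin \cite{Esk}, and their study in asymptotic cones to Dru\c tu \cite{Dru}. In our setting they are easy to find, because stabilizers are open. For $p\in X_0$ let $U_p=\prod_vU_{p,v}$ be the stabilizer of $p$ in $G$, with its Haar probability measure.

\begin{lemma}\label{lem:move}
For every $\e>0$ there is an $R(\e)$ such that for all $p\in X_0$ and $z\in X$ the set $\{k\in U_p\mid\delta(kz)>R(\e)\}$ has measure at most $\e$.
\end{lemma}

\begin{proof}
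We may assume $p=o$. Since $G$ acts cocompactly on $X$, we may also assume $z=go$ with $g\in G$. Normalize the Haar measure of the unimodular group $G$ by $\vol(U_o)=1$. The map $U_o\to\Gamma\backslash G$, $k\mapsto\Gamma kg$, preserves measure locally and is at most $|\Gamma\cap U_o|$-to-one. So the measure in question is at most
\[|\Gamma\cap U_o|\cdot\vol\{\Gamma h\mid\delta(ho)>R\}.\]
This does not depend on $g$, and it tends to zero as $R\to\infty$ because $\Gamma\backslash G$ has finite volume.
\end{proof}

Fix a nonprincipal ultrafilter $\omega$. Base points $p_n\in X_0$ and scales $\lambda_n\to\infty$ define an asymptotic cone $Y=\prod_vY_v$ of $X$. Let $Y_0\subset Y$ consist of the points $(y_n)$ with $\lim_\omega\delta(y_n)/\lambda_n=0$. A sequence $k_n\in U_{p_n}$ defines an isometry $k$ of $Y$ that preserves each factor.

We extend every $(L,C)$-quasi-isometric embedding $\varphi\colon X_0\to X$ to $X$ by composing it with a nearest point map $X\to X_0$. The defining inequalities then hold on $X$ with an additional error $L(\delta(x)+\delta(y))$. So a sequence $\varphi_n$ of such maps induces an $L$-bilipschitz embedding $\varphi_\omega\colon Y_0\to Y'$, where $Y'$ is the cone based at the points $\varphi_n(p_n)$.

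\begin{theorem}[{Kleiner--Leeb \cite[\S5.1 and \S\S6.1--6.2]{KL}}]\label{thm:kl}
An asymptotic cone $Z$ of an $m$-dimensional Euclidean building is an $m$-dimensional Euclidean building with the same spherical Weyl group, and ultralimits of apartments are apartments. Let $M\subset Z$ be a bilipschitz image of $\IR^m$ and let $y\in M$. Then
\begin{enumerate}
\item\label{kl:local} near $y$ the set $M$ agrees with a finite union of Weyl chambers with tip $y$,
\item\label{kl:hom} the map $H_m(M,M\setminus y)\to H_m(Z,Z\setminus y)$ is injective.
\end{enumerate}
\end{theorem}

Recall also that two Weyl chambers with tip $y$ intersect near $y$ in a common face. By a \emph{wall} of an apartment of $Y$ we mean any hyperplane parallel to a reflection hyperplane. We call an apartment $F\subset Y_0$ \emph{branching} if each of its walls bounds a half-apartment in $Y_0$ that meets $F$ only in this wall.

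\begin{lemma}\label{lem:branching}
Let $F^1,\dots,F^j\subset Y$ be ultralimits of apartments, and let $A_n\subset U_{p_n}$ be sets of measure at least $\e>0$. Then there are $k_n\in A_n$ such that all $kF^i$ lie in $Y_0$ and are branching.
\end{lemma}

\begin{proof}
Write $F^i=\lim_\omega F^i_n$. Fix an integer $m$, and let $n$ be large compared with $m$. In each parallel class of walls of $F^i_n$ choose walls, spaced about $\lambda_n/m$ apart, throughout the ball $B(p_n,m\lambda_n)$. Since $X$ is thick, we can attach a half-apartment along each of them. The union of $F_n^i$ with one such half-apartment is the product of a tripod and a Euclidean space.

The part of all these apartments and half-apartments that lies in the ball has a $(\lambda_n/m)$-net $Z_{n,m}$, whose cardinality has a bound $N(m)$ independent of $n$. Let $m_n\to\infty$ so slowly that $\lambda_n/m_n\to\infty$ and $R_n=R(\e/(2N(m_n)))=o(\lambda_n)$. By Lemma~\ref{lem:move} some $k_n\in A_n$ satisfies $\delta\le R_n$ on $k_nZ_{n,m_n}$. The ultralimit of the sets $Z_{n,m_n}$ contains each $F^i$, together with a half-apartment along each of its walls.
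\end{proof}

\begin{lemma}\label{lem:twoflats}
Let $Z$ be as in Theorem~\ref{thm:kl}. Let $T$ be a metric space that is the union of two copies of $\IR^m$ meeting in a single point $y$. Two bilipschitz embeddings $f,f'\colon T\to Z$ at finite distance satisfy $f(y)=f'(y)$.
\end{lemma}

\begin{proof}
It suffices to show $f(F)=f'(F)$ for each of the two copies $F$. Suppose that $z\in f(F)\setminus f'(F)$. On the boundary of a large ball $B\subset F$ the geodesic homotopy from $f$ to $f'$ misses $z$. So $f_*[B]=f'_*[B]=0$ in $H_m(Z,Z\setminus z)$. This contradicts Theorem~\ref{thm:kl}(\ref{kl:hom}). The other inclusion follows by symmetry.
\end{proof}

Each $X_v$ contains two apartments with disjoint boundaries: take any apartment and its translate by a Zariski generic element of $G_v$. Taking products, we get such a pair in $X$. In a cone based at $o$, their ultralimits meet only in the base point.

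\begin{proposition}\label{prop:uniform}
For all $L,C$ there is a $D$ such that two $(L,C)$-quasi-isometric embeddings $X_0\to X$ at finite distance are at distance at most $D$.
\end{proposition}

\begin{proof}
Otherwise there are pairs $\varphi_n,\psi_n$ whose distances $\lambda_n$ are finite and tend to infinity. After composing with elements of $\Gamma$ we have $d(\varphi_n(o),\psi_n(o))\geq\lambda_n/2$. The limits $\varphi_\omega,\psi_\omega\colon Y_0\to Y'$ are at distance at most one, and they differ at the base point. By Lemma~\ref{lem:branching} the set $Y_0$ contains two apartments that meet only in the base point. This contradicts Lemma~\ref{lem:twoflats}.
\end{proof}

\section{Splitting along the places}\label{sec:splitting}

The goal of this section is Theorem~\ref{thm:standard}, which extends quasi-isometries from $X_0$ to $X$. Until we state it, we assume $|S|\geq2$. The overall plan is that of Kapovich--Kleiner--Leeb \cite{KKL}, who treat quasi-isometries defined on a whole product. Counting walls to control an embedding is an idea that appears in \cite{FW}.

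A \emph{$v$-slice} in a product is a subset on which all coordinates other than $v$ are constant. A map $f$ \emph{splits along} a permutation $\sigma$ of $S$ if $f(y)_{\sigma v}$ depends only on $y_v$, for every $v$. If the domain is a product, this says that $f$ maps $v$-slices into $\sigma v$-slices.

\begin{lemma}\label{lem:cone}
Let $F\subset Y_0$ be a branching apartment and $f\colon Y_0\to Y'$ a bilipschitz embedding into an asymptotic cone of $X$. Then $f|_F$ splits along a rank preserving permutation.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $y\in F$. A wall through $y$ divides $F$ into halves $F_\pm$, and it bounds a third half-apartment $F_0\subset Y_0$. We have $f(F_\pm)=f(F)\cap f(F_\pm\cup F_0)$. By Theorem~\ref{thm:kl}(\ref{kl:local}) the germ of $f(F_\pm)$ at $f(y)$ is therefore a union of faces of Weyl chambers. Taking intersections, we see that the same holds for the image of every Weyl chamber of $F$ with tip $y$. Such an image is the closure of its interior in $f(F)$, so its germ is a union of chambers.

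\emph{Step 2.} Let $F^\circ$ be the open set of points of $F$ that have a neighbourhood mapped into an apartment. It is dense by Theorem~\ref{thm:kl}(\ref{kl:local}). For $y\in F^\circ$ the germs of $F$ at $y$ and of $f(F)$ at $f(y)$ consist of equally many chambers, since $Y$ and $Y'$ have the same Weyl group. By Step~1, $f$ maps chambers bijectively to chambers. Faces are intersections of chambers, so $f$ induces an automorphism of the Coxeter complex. This automorphism permutes the irreducible join factors, and these are indexed by $S$. We obtain a rank preserving permutation $\sigma_y$ such that $f$ maps the germ at $y$ of the $v$-slice into a $\sigma_yv$-slice.

Let $B\subset F^\circ$ be an open product of convex sets. As $f$ is injective, $\sigma_yv$ is locally constant along each $v$-slice of $B$. So $f$ maps the entire slice into a $w$-slice, for a unique $w$. For fixed $v$, the union of the slices belonging to a given $w$ is closed in $B$. Since $B$ is connected, only one $w$ occurs. Hence $\sigma_y$ is locally constant on $F^\circ$, and $f$ splits locally along it.

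\emph{Step 3.} Let $y\in F$ be arbitrary. Within a small product of balls around $f(y)$, the set $f(F)$ is a union of truncated chambers $C_1,\dots,C_l$. Each $C_i$ is a product of convex sets, and its interior lies in $f(F^\circ)$. By Step~2 and continuity, $f^{-1}$ splits on $C_i$ along a permutation $\tau_i$.

A face of codimension one contains nontrivial $v$-slices for all $v$ with at most one exception. So if $C_i$ and $C_j$ share such a face, then $\tau_i$ and $\tau_j$ agree with at most one exception, and hence they are equal. The faces of codimension at least two do not locally separate the manifold $f(F)$. Thus all $\tau_i$ agree. Since $F$ is connected, it follows that $\sigma_y=\sigma$ is constant on $F^\circ$.

Finally, consider a segment near $y$ along which the $v$-coordinate is constant. The $\sigma v$-coordinate of $f$ is constant on its intersection with each $f^{-1}(C_i)$. It therefore takes finitely many values on the segment, and so it is constant. Hence $f|_F$ splits along $\sigma$.
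\end{proof}

For $p\in X$ and $y\in X_v$ we write $p[y]$ for the point obtained from $p$ by replacing its $v$-coordinate with $y$.

\begin{proposition}\label{prop:generic}
Every $(L,C)$-quasi-isometry $\varphi$ of $X_0$ determines a rank preserving permutation $\sigma$ of $S$ with the following property. For each $\e>0$ there is a $\lambda_0$, depending only on $L,C,\e$, such that for $p\in X_0$ and $y\in X_v$ with $\lambda=d(y,p_v)\geq\lambda_0$, all $k\in U_{p,v}$ outside a set of measure $\e$ satisfy
\[\delta(p[ky])\le\e\lambda\qquad\text{and}\qquad d\big(\varphi(p[ky])_w,\varphi(p)_w\big)\le\e\lambda\quad\text{for all }w\neq\sigma v.\]
\end{proposition}

\begin{proof}
Call $z\in X$ \emph{$\lambda$-admissible} for $p$ if $\lambda\le d(z_v,p_v)\le2\lambda$ for all $v$. For $k\in U_p$ put
\[D_{v,w}(k_v)=d\big(\varphi(p[k_vz_v])_w,\varphi(p)_w\big).\]
Call $k$ \emph{good} if $\delta(p[k_vz_v])\le\e\lambda$ for all $v$, and there is a rank preserving permutation $\tau$ with $D_{v,w}(k_v)\le\e\lambda$ whenever $w\neq\tau v$.

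We claim that the good elements have measure at least $1-\e$ once $\lambda$ exceeds a bound depending only on $L,C,\e$. If not, take a sequence of counterexamples with $\lambda_n\to\infty$, and apartments $F_n$ containing $p_n$ and $z_n$. By Lemma~\ref{lem:branching} there are elements $k_n$, none of them good, such that $\lim_\omega k_nF_n$ lies in $Y_0$ and is branching. By Lemma~\ref{lem:cone} the map $\varphi_\omega$ splits on this apartment. So $k_n$ is good for $\omega$-almost all $n$, a contradiction.

Let $w_v(k_v)$ be the index $w$ that maximizes $D_{v,w}(k_v)$, with ties broken by a fixed order on $S$. Let $\e$ be small in terms of $L$ and $|S|$, and let $\lambda$ be large. For good $k$ the lower bound for $\varphi$ gives $D_{v,\tau v}(k_v)\geq\lambda/(2L)$, so $w_v(k_v)=\tau v$.

Choose $k$ at random, and let $k'$ arise from $k$ by choosing the $v$-component anew and independently. With probability at least $1-2\e$ both are good. Their permutations then agree away from $v$, so they also agree at $v$. Consequently $w_v$ takes one value $\sigma_{p,z}(v)$ with probability at least $1-2\e$. For small $\e$ the map $\sigma_{p,z}$ coincides with $\tau$ for some good $k$, so it is a rank preserving permutation.

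It remains to show that $\sigma_{p,z}$ does not depend on $p$ and $z$. The value $\sigma_{p,z}(v)$ is the most likely value of $w_v$, so it depends only on $p$ and $z_v$. Hence the permutation does not change when we alter one coordinate of an admissible point. Any two admissible points at large scales are connected by such steps through admissible points at large scales. So $\sigma_{p,z}=\sigma_p$.

Given $p,p'\in X_0$, the group $U_p\cap U_{p'}$ has positive measure in both $U_p$ and $U_{p'}$. Take $\e$ very small, $\lambda$ very large, and $z$ admissible for both points. Then some $k\in U_p\cap U_{p'}$ is good for both, with permutations $\sigma_p$ and $\sigma_{p'}$. The points $p[k_vz_v]$ and $p'[k_vz_v]$ are at distance at most $d(p,p')$, and $\delta\le\e\lambda$ at both. So the two values of $D_{v,w}(k_v)$ differ by at most $2L\e\lambda+o(\lambda)$. This forces $\sigma_p=\sigma_{p'}$.

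The proposition follows by completing $y$ to an admissible point and renaming $\e$.
\end{proof}

\begin{lemma}\label{lem:lift}
There is a constant $C_2$ such that for $p\in X_0$ and $y\in\Gamma o_v$ there is a $q\in X_0$ with $q_v=y$ and $d(p,q)\le C_2\,d(p_v,y)+C_2$.
\end{lemma}

\begin{proof}
By Remark~\ref{rem:facts}(\ref{fact:dense}) we have $\Gamma o_v=G_vo_v$, which is coarsely dense in $X_v$. Join $p_v$ to $y$ by a chain in this orbit with steps of bounded length, using a number of steps that is linear in the distance. Up to the action of $\Gamma$ there are only finitely many possible steps from a point of $X_0$, and we fix a lift for each of them.
\end{proof}

\begin{proposition}\label{prop:fibres}
For all $L,C$ there is a $D$ such that every $(L,C)$-quasi-isometry $\varphi$ of $X_0$, with its permutation $\sigma$, satisfies
\[d\big(\varphi(p)_{\sigma v},\varphi(q)_{\sigma v}\big)\le D\qquad\text{for all }p,q\in X_0\text{ with }p_v=q_v.\]
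\end{proposition}

\begin{proof}
Suppose not. Then there are $v$, $w$, quasi-isometries $\varphi_n$ whose permutations send $v$ to $w$, and numbers $\e_n>0$, such that the finite quantities
\[D_n=\sup\big\{d(\varphi_n(p)_w,\varphi_n(q)_w)-\e_nd(p,q)^2\ \big|\ p,q\in X_0,\ p_v=q_v\big\}\]
tend to infinity. Let $p_n,q_n$ realize $D_n$ up to an error of $1$. After composing with elements of $\Gamma$ we have $p_n=o$. Put
\[\ell_n=d(p_n,q_n),\qquad\lambda_n=d(\varphi_n(p_n)_w,\varphi_n(q_n)_w).\]
Then $D_n+\e_n\ell_n^2\le\lambda_n+1$ and $\lambda_n\le L\ell_n+C$. So $\lambda_n\to\infty$, and $\e_n\ell_n$ is bounded.

Suppose that $y_n\in X_v$ are points for which $\delta(p_n[y_n])$ and $\delta(q_n[y_n])$ are $o(\lambda_n)$. By Lemma~\ref{lem:lift}, the points $p_n[y_n]$ and $q_n[y_n]$ lie within $o(\lambda_n)$ of two points of $X_0$ with equal $v$-coordinate. The distance between these two is $\ell_n+o(\lambda_n)$. The definition of $D_n$ now gives
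\begin{equation}\label{eq:close}
d\big(\varphi_n(p_n[y_n])_w,\varphi_n(q_n[y_n])_w\big)\le D_n+\e_n\big(\ell_n+o(\lambda_n)\big)^2+o(\lambda_n)\le\lambda_n+o(\lambda_n).
\end{equation}

Fix two apartments of $X_v$ with disjoint boundaries, and let $T$ be the union of their ultralimits at the scales $\lambda_n$. Let $Z_n$ be a $(\lambda_n/m_n)$-net in the part of the two apartments whose distance from $o_v$ lies between $\lambda_n/m_n$ and $m_n\lambda_n$, with $|Z_n|$ bounded in terms of $m_n$. Let $m_n\to\infty$ slowly. Since $U_{p_n,v}=U_{q_n,v}$, we can find one $k_n$ in this group for which the estimates of Proposition~\ref{prop:generic} hold for all $y\in Z_n$, at both $p_n$ and $q_n$, with a value of $\e$ that tends to zero. The ultralimit of the $Z_n$ is $T$. The formulas
\[f((y_n))=\big(\varphi_n(p_n[k_ny_n])_w\big),\qquad f'((y_n))=\big(\varphi_n(q_n[k_ny_n])_w\big)\]
define maps from $T$ to the cone of $X_w$ based at the points $\varphi_n(p_n)_w$. Both are bilipschitz embeddings, because the coordinates other than $w$ become constant in the limit.

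By \eqref{eq:close} the maps $f$ and $f'$ are at distance at most one. At the base point their distance is exactly one. As $\dim X_w=\dim X_v$, this contradicts Lemma~\ref{lem:twoflats}.
\end{proof}

From now on $|S|=1$ is allowed again.

\begin{definition}
A \emph{standard map} is a map $\Phi\colon X\to X$ of the form $\Phi(x)_{\sigma v}=\varphi_v(x_v)$ such that
\begin{itemize}
\item $\sigma$ is a rank preserving permutation of $S$,
\item each $\varphi_v\colon X_v\to X_{\sigma v}$ is a quasi-isometry, and is an isometry if $\dim X_v\geq2$,
\item $\Phi(X_0)$ is at finite Hausdorff distance from $X_0$.
\end{itemize}
A set of standard maps is \emph{uniform} if their quasi-isometry constants and these Hausdorff distances are bounded. It is \emph{based} if, in addition, $d(\Phi(o),o)$ is bounded.
\end{definition}

Compositions of standard maps are standard, and every standard map has a standard quasi-inverse. If $\calf$ is uniform, then so is $\Gamma\calf\Gamma$. Multiplying each member of a uniform set on the left by a suitable element of $\Gamma$ produces a based set.

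\begin{theorem}\label{thm:standard}
For all $L,C$ there is a uniform set of standard maps such that each $(L,C)$-quasi-isometry of $X_0$ is at uniformly bounded distance from the restriction of one of them.
\end{theorem}

\begin{proof}
If $|S|=1$, then $X$ is irreducible of dimension at least two. By the function field case of the main theorem of \cite{Wor07}, every quasi-isometry of $X_0$ is at finite distance from the restriction of an isometry of $X$. Proposition~\ref{prop:uniform} bounds this distance uniformly.

Let $|S|\geq2$. For $y\in X_v$ choose $p\in X_0$ with $p_v$ nearest to $y$, and put $\varphi_v(y)=\varphi(p)_{\sigma v}$. By Proposition~\ref{prop:fibres} the product of these maps is uniformly close to $\varphi$ on $X_0$. By the same proposition and Lemma~\ref{lem:lift}, each $\varphi_v$ is coarsely Lipschitz with uniform constants.

Apply this also to a quasi-inverse $\bar\varphi$, with permutation $\bar\sigma$. For $p\in X_0$ the point $\bar\varphi_{\sigma v}\varphi_v(p_v)$ is uniformly close to $p_{\bar\sigma\sigma v}$. By Remark~\ref{rem:facts}(\ref{fact:dense}), every coordinate $u\neq v$ is unbounded on $\{p\in X_0\mid p_v=o_v\}$. So $\bar\sigma\sigma v=v$. Hence the $\varphi_v$ are quasi-isometries with uniform constants.

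If $\dim X_v\geq2$, then $X_v$ is thick and irreducible with Moufang boundary. By \cite[Theorem~1.1.3]{KL} the map $\varphi_v$ is at uniformly bounded distance from a homothety. A homothety maps alcoves to alcoves, so it is an isometry by our normalization.
\end{proof}

\section{The action on the cusps}\label{sec:cusps}

Each component $\varphi_v$ of a standard map induces a map $\partial X_v\to\partial X_{\sigma v}$ that carries faces to faces. We now use reduction theory to show that it respects the rational structure.

\begin{proposition}\label{prop:cusps}
Every standard map $\Phi$ induces a permutation $\Phi_*$ of $\Xi$ such that, for all $v$ and $Q$, the map $\varphi_v$ carries the face of $Q$ to the face of $\Phi_*Q$. If $Q$ is fixed and $\Phi$ ranges over a based set, then $\Phi_*Q$ takes only finitely many values.
\end{proposition}

The first property determines $\Phi_*$. So $\Phi\mapsto\Phi_*$ is compatible with composition and with quasi-inverses, and it extends the action of $\Gamma$ by conjugation. We prove the proposition in two cases. Both use the following observation.

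\begin{lemma}\label{lem:ray}
Let $h$ be a Busemann function on a complete $\mathrm{CAT}(0)$ space and $c$ a geodesic ray with $h(c(s))\geq s-O(1)$. Then $c$ ends at the centre of $h$.
\end{lemma}

\begin{proof}
The function $h\circ c$ is concave with slope at most one, so its slope is one everywhere. Thus $c(s)$ is the point nearest to $c(0)$ in the horoball $\{h\geq h(c(0))+s\}$. This point lies on the ray from $c(0)$ to the centre.
\end{proof}

\subsection{The case without trees}

Assume that $\dim X_v\geq2$ for all $v$, so that standard maps are isometries. The next lemma is the analogue of a theorem of Hattori \cite{Hat} for symmetric spaces.

\begin{lemma}\label{lem:rational}
A point $\xi\in\partial X$ is rational if and only if its Busemann function is bounded above on $X_0$.
\end{lemma}

\begin{proof}
One direction is part of Lemma~\ref{lem:depth}. Suppose that the Busemann function of $\xi$ is bounded above on $X_0$, and let $c$ be the ray from $o$ to $\xi$. Then $\delta(c(s))\geq s-O(1)$. By Lemma~\ref{lem:depth} there are functions $h_n=h_{P_n,a_n}$ with $h_n(c(n))\geq n-O(1)$. The values $h_n(o)$ are bounded below by the Lipschitz property, and above by Lemma~\ref{lem:depth}.

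Pass to a subsequence with $a_n\to a$, and let $Q_{n,i}$ be the cusps containing $P_n$. All values $h_{Q_{n,i}}(o)$ have a common upper bound. So those with $a_i>0$ are also bounded below. By Theorem~\ref{thm:harder}(\ref{h:finite}) we may assume that $Q_{n,i}$ does not depend on $n$ whenever $a_i>0$. Let $P$ be one of the $P_n$. The remaining summands of $h_n$ have Lipschitz constants tending to zero, so $h_n-h_n(o)$ converges pointwise to $h_{P,a}-h_{P,a}(o)$.

For $s\le n$, concavity gives $h_n(c(s))-h_n(o)\geq\frac sn(n-O(1))$. In the limit we get $h_{P,a}(c(s))-h_{P,a}(o)\geq s$. So $\xi=\xi(P,a)$ by Lemma~\ref{lem:ray}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cusps} in this case]
By Lemma~\ref{lem:rational} the isometry $\Phi$ permutes the rational points. It also permutes the open faces of $\partial X$. The faces of cusps are exactly those that contain a single rational point. This defines $\Phi_*$.

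Let $Q'=\Phi_*Q$. Then $h_Q\circ\Phi^{-1}=h_{Q'}+\kappa$ for a constant $\kappa$. The supremum of the left side over $X_0$ differs from $\sup_{X_0}h_Q$ by at most the Hausdorff distance between $\Phi(X_0)$ and $X_0$. The numbers $\sup_{X_0}h_{Q'}$ take finitely many values, by Theorem~\ref{thm:harder}(\ref{h:inv}). So $\kappa$ is bounded as $\Phi$ ranges over a based set. Hence $h_{Q'}(o)=h_Q(\Phi^{-1}o)-\kappa$ is bounded below, and Theorem~\ref{thm:harder}(\ref{h:finite}) applies.
\end{proof}

\subsection{The case with a tree}

Assume that some $X_v$ is a tree. Then $r=1$, and we can use the horoballs of Corollary~\ref{cor:rankone}.

\begin{proof}[Proof of Proposition~\ref{prop:cusps} in this case]
Let $\Phi$ range over a uniform set. There are constants $L',C'$ with $\delta(\Phi x)\geq\delta(x)/L'-C'$. Choose $s$ such that each $\Phi$ maps points at distance at most one to points at distance less than $s$. The horoballs $B_{Q'}(t_0+s)$ are at distance at least $s$ from each other.

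By Corollary~\ref{cor:rankone} there is a $t$, independent of $\Phi$ and $Q$, such that $\Phi(B_Q(t))$ lies in the union of these horoballs. Since $B_Q(t)$ is convex, its image lies in a single one, say $B_{Q'}(t_0+s)$. Put $\Phi_*Q=Q'$. The same corollary shows that $h_{Q'}(\Phi x)\to\infty$ as $h_Q(x)\to\infty$.

Now fix all coordinates but $v$, and let $c$ be a ray in $X_v$ that ends at $\xi_{Q,v}$. If $X_v$ is a tree, then $h_{Q',\sigma v}$ tends to infinity along $\varphi_v\circ c$. So this quasi-geodesic ends at $\xi_{Q',\sigma v}$.

If $X_v$ is not a tree, then the isometry $\varphi_v$ maps a horoball centred at $\xi_{Q,v}$ into a horoball centred at $\xi_{Q',\sigma v}$. The latter therefore contains a ball of radius $\lambda-O(1)$ around $\varphi_v(c(\lambda))$. Geodesics in a building extend, so its Busemann function is at least $\lambda-O(1)$ at that point. Lemma~\ref{lem:ray} gives $\varphi_v(\xi_{Q,v})=\xi_{Q',\sigma v}$.

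Applying this to a quasi-inverse shows that $\Phi_*$ is bijective. Finally, fix $x\in B_Q(t)$. If $\Phi$ ranges over a based set, then $\Phi x$ stays in a bounded set and $h_{Q'}(\Phi x)>t_0$. By Theorem~\ref{thm:harder}(\ref{h:finite}) only finitely many $Q'$ occur.
\end{proof}

\section{Reducing to finitely many cosets}\label{sec:reducing}

Let $\Omega$ be an algebraically closed extension of $K$ that contains all $K_v$, $v\in S$. The group $\bG(\Omega)$ acts on the parabolic subgroups of $\bG_\Omega$, and $\Xi$ is a set of such subgroups. The pointwise stabilizer of $\Xi$ is a proper Zariski closed subgroup normalized by $\Gamma$, so it is central. Since the Zariski topology is noetherian, there is a finite set $E_0\subset\Xi$ whose pointwise stabilizer is already central. We enlarge $E_0$ so that it meets every $\Gamma$-orbit and has at least three elements.

A permutation of $\Xi$ is called \emph{algebraic} if it is induced by an element of $\bG(\Omega)$. An algebraic permutation is determined by its restriction to $E_0$.

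\begin{proposition}\label{prop:algebraic}
For every standard map $\Phi$ and every $\gamma\in\Gamma$ the permutation $\Phi_*\gamma\Phi_*^{-1}$ is algebraic.
\end{proposition}

\begin{proof}
Suppose first that $\dim X_v\geq2$ for some $v$. Then $\partial X_v$ is an irreducible Moufang building of rank at least two, and its root groups are determined by the building \cite[Chapter~7]{AB}. By Remark~\ref{rem:facts}(\ref{fact:open}) they generate the image of $G_v$. So the isometry $\varphi_v$ conjugates the image of $G_v$ to the image of $G_{\sigma v}$. The claim follows from Proposition~\ref{prop:cusps}.

Now suppose that all $X_v$ are trees. Then $|S|\geq2$. The argument below is modelled on the usual way of playing two factors against each other in superrigidity for products; compare \cite{Sha}. Let $\calf=\Gamma\Phi\Gamma$, and let $E\subset\Xi$ be finite with $|E|\geq3$. For maps $q,q'\colon E\to\Xi$ write $q\sim q'$ if $q'=gq$ for some $g\in\bG(\Omega)$. Put
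\[\Gamma_E=\{\gamma\in\Gamma\mid\Psi_*\gamma|_E\sim\Psi_*|_E\text{ for all }\Psi\in\calf\}.\]
This is a subgroup, because $\calf\Gamma=\calf$.

\emph{Claim: for each $v$ there is a compact open subgroup $U_v\subset G_v$ with $\Gamma\cap U_v\subset\Gamma_E$.}

Otherwise there are $\gamma_n\in\Gamma$ that tend to $1$ in $G_v$, and $\Psi_n\in\calf$, with $(\Psi_n)_*\gamma_n|_E\not\sim(\Psi_n)_*|_E$. Multiplying on the left by elements of $\Gamma$, we may assume that the set of the $\Psi_n$ is based. Choose $\beta_n\in\Gamma$ such that the set of the $\beta_n\Psi_n\gamma_n$ is also based. By Proposition~\ref{prop:cusps} we may pass to a subsequence along which
\[(\Psi_n)_*|_E=q\qquad\text{and}\qquad\beta_n(\Psi_n)_*\gamma_n|_E=q'\]
do not depend on $n$.

Put $w=\sigma v$, and regard cusps as ends of the trees. The $v$-components of the $\Psi_n$ are quasi-isometries $X_v\to X_w$ with common constants, and they map $o_v$ into a bounded set. So their boundary maps are equicontinuous. Since $\gamma_n\to1$ in $G_v$, it follows that
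\[\beta_n^{-1}q'=(\Psi_n)_*\gamma_n|_E\longrightarrow q\qquad\text{in }(\partial X_w)^E.\]
The maps $q$ and $q'$ are injective, and $G_w$ acts properly on triples of distinct ends. So a subsequence of the $\beta_n^{-1}$ converges to some $g\in G_w$, and $gq'=q$. But then $\beta_n^{-1}q'\sim q'\sim q$ for all $n$. This contradiction proves the claim.

Fix places $v\neq u$. By the claim and Remark~\ref{rem:facts}(\ref{fact:dense}), the closure of $\Gamma_E$ in $G_v$ contains both the open subgroup $U_v$ and the unbounded subgroup $\Gamma\cap U_u$. By Remark~\ref{rem:facts}(\ref{fact:open}) this closure is $G_v$. So for each $\gamma\in\Gamma$ there is a $\gamma'\in\Gamma_E$ with $\gamma^{-1}\gamma'\in\Gamma\cap U_v\subset\Gamma_E$. Hence $\Gamma_E=\Gamma$.

Thus $\Phi_*\gamma\Phi_*^{-1}$ agrees with an element of $\bG(\Omega)$ on every finite subset of $\Xi$. For subsets that contain $E_0$, these elements differ only by central elements. So one of them induces $\Phi_*\gamma\Phi_*^{-1}$ on all of $\Xi$.
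\end{proof}

Let $\gamma_1,\dots,\gamma_m$ generate $\Gamma$, and put $E_1=E_0\cup\gamma_1E_0\cup\dots\cup\gamma_mE_0$.

\begin{proposition}\label{prop:determined}
Let $\Psi$ be a standard map that does not permute the factors, and suppose that $\Psi_*$ fixes $E_1$ pointwise. Then $\Psi|_{X_0}$ is at finite distance from the identity.
\end{proposition}

\begin{proof}
The permutations $\Psi_*\gamma_i\Psi_*^{-1}$ and $\gamma_i$ agree on $E_0$, and both are algebraic by Proposition~\ref{prop:algebraic}. So they are equal, and $\Psi_*$ commutes with $\Gamma$. As it fixes a point in each orbit, it is the identity.

Let $\psi_v$ be the components of $\Psi$. If $X_v$ is a tree, then $|S|\geq2$ and $\Gamma$ is dense in $G_v$. So the ends $\xi_{Q,v}$ are dense in $\partial X_v$, and $\psi_v$ induces the identity on $\partial X_v$. Every vertex is the centre of an ideal triangle, so $\psi_v$ has bounded displacement.

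If $X_v$ is not a tree, then $\psi_v\gamma\psi_v^{-1}$ acts on $\partial X_v$ as an element of $G_v$, as in the proof of Proposition~\ref{prop:algebraic}. This element agrees with $\gamma$ on $\Xi$, so it differs from $\gamma$ by a central element. An isometry of $X_v$ is determined by its action on $\partial X_v$. Hence $\psi_v$ commutes with $\Gamma$, and its displacement is constant on $\Gamma o_v$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $K$ be a global function field, $S$ a finite nonempty set of places, and $\bG$ a simply connected, absolutely almost simple, $K$-isotropic $K$-group with $\sum_{v\in S}\rk_{K_v}\bG\geq2$. Then every group commensurable with $\bG(\calo_S)$ is rigid.
\end{theorem}

\begin{proof}
It suffices to check the assumptions of Proposition~\ref{prop:axioms} for the group $\Gamma$ of Convention~\ref{conv}.

An element with finite conjugacy class commutes with a subgroup of finite index, and such a subgroup is Zariski dense. So the element is central, and hence trivial. This is assumption (\ref{ax:icc}). Assumption (\ref{ax:uniform}) is Proposition~\ref{prop:uniform}.

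For (\ref{ax:finite}), fix $L$ and $C$. By Theorem~\ref{thm:standard} there is a based set $\calf$ of standard maps that represents the coset of every $(L,C)$-quasi-isometry. By Proposition~\ref{prop:cusps} the pair $(\sigma,\Phi_*|_{E_1})$ takes only finitely many values for $\Phi\in\calf$. Suppose that $\Phi$ and $\Phi'$ give the same pair. Then Proposition~\ref{prop:determined} applies to the composition of $\Phi'$ with a quasi-inverse of $\Phi$. So $\Phi$ and $\Phi'$ define the same element of $\QI(\Gamma)$.
\end{proof}

\section{Extensions}

\subsection{Arbitrary lattices}

Let $H=\prod_{i=1}^l\mathbf H_i(k_i)$, where the $k_i$ are local fields of positive characteristic and each $\mathbf H_i$ is a connected, absolutely almost simple, isotropic $k_i$-group.

\begin{corollary}\label{cor:lattices}
Every finitely generated, irreducible, non-uniform lattice in $H$ is rigid.
\end{corollary}

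\begin{proof}
If $H$ has rank one, then its non-uniform lattices are not finitely generated \cite{Lub}. Otherwise the arithmeticity theorem of Margulis and Venkataramana \cite[Chapter~IX]{Mar}, \cite{Ven} shows that the lattice is abstractly commensurable with a group $\bG(\calo_S)$, where $\bG$ is simply connected and absolutely almost simple, with local ranks of sum at least two. Since the lattice is not cocompact, $\bG$ is $K$-isotropic \cite{Har}. Now apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{Classification}

\begin{corollary}
Two lattices as in Corollary~\ref{cor:lattices}, possibly in different groups $H$, are quasi-isometric if and only if they have isomorphic subgroups of finite index.
\end{corollary}

\begin{proof}
Suppose that they are quasi-isometric. By rigidity, a subgroup of finite index in the first maps with finite kernel onto a subgroup of finite index in the second. Finitely generated linear groups are residually finite, so we can remove the kernel by passing to a smaller subgroup of finite index. The converse is clear.
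\end{proof}

\begin{example}
The group $\SL_2(\IF_p[t,t^{-1}])$ is a lattice acting on a product of two $(p+1)$-regular trees, and these products are quasi-isometric for all primes $p$. Every subgroup of finite index contains elements of order $p$, while all torsion elements of a proper principal congruence subgroup have $p$-power order. So the groups belonging to different primes are not quasi-isometric.
\end{example}

\end{document}
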